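\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\renewcommand{\theproblem}{\Roman{problem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

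\begin{document}
\title{A sharp gap theorem characterizing projective space and hyperquadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Positivity of tangent bundle, projective space, hyperquadrics, pseudoeffective threshold, minimal rational curves}
\subjclass[2020]{14M20, 14J45}

\begin{abstract}
We show that a smooth complex projective variety of Picard number $1$ is a projective space or a hyperquadric if the $k^{th}$ symmetric power of an ample vector bundle maps nontrivially to the $m^{th}$ symmetric power of its tangent bundle for some $k>2m/3$. The constant $2/3$ is optimal. In dimension at least $2$, the pseudoeffective threshold of the tangent bundle is $1$, $2/3$, or at most $1/2$. We also treat arbitrary Picard number, and we extend Wahl's theorem, with the optimal constant, from derivations to differential operators of every order.
\end{abstract}
\maketitle

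\section{Introduction}
Since Mori's theorem on ample tangent bundles \cite{Mor79}, projective spaces and hyperquadrics have been recognized by weaker and weaker positivity conditions on tensor fields. The known conditions ask for at least one ample twist for each tangent factor. In this note we find how far this ratio can be lowered for symmetric tensors. For an ample line bundle $\cL$ on a smooth complex projective variety $X$, put
\[
\alpha(X,\cL)=\sup\left\{\,k/m\ :\ m>0,\ H^0(X,\Sym^mT_X\otimes\cL^{-k})\neq0\,\right\}.
\]
This is the pseudoeffective threshold of $T_X$ with respect to $\cL$. We write $Q_n\subseteq\PP^{n+1}$ for a smooth quadric and abbreviate ``variety of minimal rational tangents'' to VMRT. We prove the following.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex projective variety of dimension $n$ and Picard number $1$. If there is a nonzero morphism $\Sym^k\cE\to\Sym^mT_X$, where $\cE$ is an ample vector bundle and $3k>2m>0$, then $X\cong\PP^n$ or $X\cong Q_n$.

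Moreover, for any such variety of Picard number $1$, with or without this morphism, an ample line bundle $\cL$ satisfies $\alpha(X,\cL)\leq 1/2$ except in the following cases:
\begin{enumerate}[leftmargin=*]
\item $(X,\cL)\cong(\PP^1,\OO(d))$ with $d\leq3$, and $\alpha(X,\cL)=2/d$.
\item $(X,\cL)\cong(\PP^n,\OO(1))$ with $n\geq2$ or $(Q_n,\OO(1))$ with $n\geq3$, and $\alpha(X,\cL)=1$.
\item $X$ is covered by rational curves of $\cL$-degree $1$, the projective dual of their VMRT at a general point is the cubic hypersurface defined by a section of $\Sym^3T_X\otimes\cL^{-2}$, and $\alpha(X,\cL)=2/3$.
\end{enumerate}
\end{theorem}

Case (3) occurs for the Lagrangian Grassmannian $\LG(3,6)$, and the value $1/2$ occurs for Grassmannians of lines (Remark~\ref{rem:sharp}). Theorem~\ref{thm:main} therefore solves the following problem, with answer $c=2/3$.

\begin{problem}\label{prob}
Is there a constant $c<1$, independent of the dimension, such that every polarized manifold of Picard number $1$ with $\alpha(X,\cL)>c$ is a projective space or a hyperquadric? If so, what is the least one?
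\end{problem}

The same method applies in any Picard number, and to differential operators on cones. We say that $(X,\cL)$ is \emph{fibered in} a polarized variety $(F,\cL_F)$ if some dense open subset of $X$ has a proper morphism whose general fiber, polarized by $\cL$, is isomorphic to $(F,\cL_F)$.

\begin{theorem}\label{thm:general}
Let $\cL$ be an ample line bundle on a smooth complex projective variety $X$, and let $R=\bigoplus_{j\geq0}H^0(X,\cL^j)$.
\begin{enumerate}[leftmargin=*]
\item If $\alpha(X,\cL)>2/3$, then $(X,\cL)$ is fibered in $(\PP^r,\OO(1))$ or in $(Q_r,\OO(1))$ for some $r\geq1$.
\item If $R$ has a nonzero homogeneous differential operator of order $m$ and degree $-k$ with $2k>m$, then $(X,\cL)$ is fibered in $(\PP^r,\OO(1))$ for some $r\geq1$. If in addition $X$ has Picard number $1$, then $R$ is a polynomial ring.
\end{enumerate}
\end{theorem}

\subsection{Earlier results and background}

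We recall the results that lead to Problem~\ref{prob}. The case of vector fields goes back to 1983.

\begin{theorem}[\cite{Wah83}]\label{thm:wahl}
If $\cL$ is ample and $H^0(X,T_X\otimes\cL^{-1})\neq0$, then $(X,\cL)$ is $(\PP^n,\OO(1))$ or $(\PP^1,\OO(2))$.
\end{theorem}

In particular, a section ring with a derivation of negative degree is a polynomial ring. Theorem~\ref{thm:general}(2) is the analogue for operators of higher order. Andreatta and Wi\'sniewski \cite{AW01} replaced $\cL$ in Theorem~\ref{thm:wahl} by an ample vector bundle, and Araujo, Druel and Kov\'acs \cite{ADK08} treated exterior powers. Druel and Paris then dealt with all tensors.

\begin{theorem}[\cite{DP13}]
If $\cL$ is ample and $H^0(X,T_X^{\otimes m}\otimes\cL^{-m})\neq0$ for some $m>0$, then $(X,\cL)$ is $(\PP^n,\OO(1))$ or $(Q_n,\OO(1))$.
\end{theorem}

Ghosh recently proved Kov\'acs' conjecture on exterior powers of ample bundles, together with its symmetric counterpart.

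\begin{theorem}[\cite{Gho26}]\label{thm:ghosh}
If $\Sym^m\cE\subseteq\Sym^mT_X$ for an ample vector bundle $\cE$ and some $m>0$, then $X$ is $\PP^n$ or $Q_n$.
\end{theorem}

All these statements concern the ratio $k/m=1$. For arbitrary tensors there is no gap below this ratio, because a cubic hypersurface of dimension $n$ has $\bigwedge^nT_X\cong\OO(n-1)$. Problem~\ref{prob} asks whether symmetric tensors behave differently. The threshold $\alpha$ was computed for irreducible Hermitian symmetric spaces by Shao \cite{Sha}, and for all rational homogeneous spaces of Picard number $1$ by Fu and Liu \cite{FL24}. Using the total dual VMRT of \cite{HR04} and \cite{HLS22}, Fu and Liu also obtained the following bound.

\begin{theorem}[\cite{FL24}]\label{thm:FL}
Let $X$ be a Fano manifold of Picard number $1$ and $C$ a minimal rational curve. If the projective dual of the VMRT at a general point is a hypersurface of degree $a$, then $\alpha(X,\cL)\leq 2/(a\,\cL\cdot C)$.
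\end{theorem}

This leaves open the case of a dual defective VMRT, in which there is no divisor to compute with. The classical results on dual defective manifolds cannot be applied either, since a VMRT may be singular \cite{HK15} or reducible. Our main new step is Theorem~\ref{thm:secant}: on every uniruled projective manifold, the secant lines of the dual of the VMRT fill the ambient space, unless the VMRT is a single linear space. This gives $\alpha\leq1/2$ in the remaining case, with no assumption on the singularities of the VMRT, on the sections of $\cL$, or on the stability of $T_X$.

The proof uses the characteristic foliation of a uniruled subvariety of a symplectic manifold, a device familiar from \cite{CMSB02}, \cite{Wie03} and \cite{HR04}. We pass from tangent spaces that meet to leaves that meet, as in the clean intersection argument of Hwang and Mok \cite{HM04}. For a VMRT with linear components, Theorem~\ref{thm:secant} says that the components are disjoint, which is due to Hwang \cite{Hwa07}.

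\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:general}}

\subsection{Characterizing the dual of the VMRT}
Let $X$ be a smooth uniruled projective variety of dimension $n$. Fix a \emph{minimal family} $\cK$. By this we mean a dominating irreducible component of the space of rational curves such that, for general $x\in X$, the normalized space $\cK_x$ of members through $x$ is proper. A dominating component of least degree with respect to an ample divisor is an example. We write $f:\PP^1\to X$ for a parametrized member, with $f(0)=x$, and $C$ for its class. We use the following standard facts \cite[II.3, IV.2]{Kol96}, \cite[\S1]{Hwa01}, in which $x$ is general.
\begin{itemize}[leftmargin=*]
\item Every member through $x$ is free. The variety $\cK_x$ is smooth and projective of pure dimension $p=-K_X\cdot C-2$. Its universal family is a $\PP^1$-bundle with a section mapped to $x$.
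\item A general member of each component of $\cK_x$ is \emph{standard}, that is,
\begin{equation}\label{eq:standard}
f^*T_X\cong\OO(2)\oplus\OO(1)^{\oplus p}\oplus\OO^{\oplus(n-1-p)}.
\end{equation}
Let $T_f^+\subseteq T_xX$ be the fiber at $0$ of $\OO(2)\oplus\OO(1)^{\oplus p}$.
\item The map $f\mapsto[f'(0)]$ is an immersion at standard members. The closure $Z_x$ of its image is the VMRT. It has pure dimension $p$, and for general $f$ its affine tangent space at $[f'(0)]$ is $T_f^+$.
\item A general member of $\cK$ avoids any given closed subset of codimension at least $2$.
\end{itemize}
We call $Z_x$ \emph{linear} if it is a single linear subspace. This is the case when $p=n-1$, so in the rest of this subsection we assume $p<n-1$.

Let $\pi:T^*X\to X$ be the total space of the cotangent bundle. A section $\omega\in H^0(\PP^1,f^*\Omega_X)$ defines a morphism $\PP^1\to T^*X$, which we call a \emph{lift} of $f$. By \eqref{eq:standard}, the values at $0$ of the lifts of a standard member form the annihilator $N_f\subseteq T_x^*X$ of $T_f^+$. Let $\cS$ be the smooth irreducible variety of pairs consisting of a standard member and a nonzero $\omega$. Let $\cP\to\cS$ be the universal $\PP^1$-bundle, let $\epsilon:\cP\to T^*X$ be the evaluation map, and let $Y$ be the closure of its image. Then $Y$ is irreducible, and for general $x$ the fiber $Y_x$ is the cone over the projective dual $Z_x^\vee$.

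For a general point $y=(x,\xi)$ of $Y$, set
\[
\Lambda_\xi=(T_\xi Y_x)^\perp\subseteq T_xX,\qquad \kappa=\dim\Lambda_\xi=2n-\dim Y\geq1 .
\]
By the reflexivity theorem, $\Lambda_\xi$ is the cone over the fiber at $[\xi]$ of the conormal variety of $Z_x$. Hence
\begin{equation}\label{eq:contact}
\text{a general $v\in\Lambda_\xi$ is tangent to a standard member $f$ through $x$ with $\xi\in N_f$.}
\end{equation}
More precisely, the fiber of $\cP$ over $x$ maps generically finitely to the conormal variety, taken with $\xi$ not projectivized. So every component of $\epsilon^{-1}(y)$ has dimension $\kappa-1$, and the tangent directions of its members are dense in the projectivization of $\Lambda_\xi$.

We first show that the lifts sweep out complete leaves of a foliation.

\begin{lemma}\label{lem:leaves}
There is a foliation $\cN$ of rank $\kappa$ on $Y$ with the following properties at a general point $y=(x,\xi)$.
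\begin{enumerate}[leftmargin=*]
\item The differential of $\pi$ maps $\cN_y$ isomorphically onto $\Lambda_\xi$.
\item The Zariski closure $\Pi_y\subseteq T^*X$ of the leaf through $y$ is complete of dimension $\kappa$.
\item For each component $A^\circ$ of $\epsilon^{-1}(y)$, the family of lifts over $A^\circ$ extends to a $\PP^1$-bundle $\cU\to A$ over a normal projective model $A$ of $A^\circ$, with a generically finite surjection $u:\cU\to\Pi_y$ that contracts a section to $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta$ be the tautological $1$-form on $T^*X$, and let $\cN_y$ be the orthogonal of $T_yY$ for the symplectic form $d\theta$. It has dimension $\kappa$. The vertical subspace $T_x^*X$ is Lagrangian, and together with $T_yY$ it spans the tangent space of $T^*X$. Hence $\cN_y$ contains no nonzero vertical vector. Its image in $T_xX$ annihilates $T_\xi Y_x$, so it equals $\Lambda_\xi$. This is (1).

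Every holomorphic $1$-form on $\cP$ is pulled back from $\cS$, since the fibers are projective lines. So $\epsilon^*d\theta$ is pulled back from $\cS$. As $\epsilon:\cP\to Y$ is generically submersive, the lifts are tangent to $\cN$. By (1) and \eqref{eq:contact}, the tangent vectors of the lifts through $y$ are dense in $\cN_y$. In particular $\cN_y\subseteq T_yY$. Thus $\cN$ is the kernel of the closed form $d\theta|_Y$, and is a foliation.

A section of $f^*\Omega_X$ with $f$ free is determined by its value at $0$, because $f^*\Omega_X$ has no summand of positive degree. So $A^\circ$ injects into $\cK_x$. Let $A$ be the normalization of the closure of its image, and let $\cU\to A$ be the induced $\PP^1$-bundle, with evaluation map $e:\cU\to X$. The lifts define a rational section $\omega$ of $e^*\Omega_X$. It is regular over a dense open subset of $A$, and it equals $\xi$ along the marked section.

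Suppose that $\omega$ has a pole over a prime divisor of $A$. At a general point of that divisor, the leading coefficient of $\omega$ is a nonzero section of $f^*\Omega_X$ that vanishes at $0$. This is impossible, as $f$ is free. Since $\cU$ is normal, $\omega$ is regular and gives a morphism $u:\cU\to T^*X$.

The image of $u$ is complete, and its tangent cone at $y$ contains $\cN_y$. Since $\dim\cU=\kappa$, the map $u$ is generically finite. The lifts are tangent to $\cN$, so an analytic neighborhood of a general point of the marked section maps into the leaf through $y$. Both this leaf and $u(\cU)$ have dimension $\kappa$. Hence $u(\cU)$ is the Zariski closure of the leaf, which proves (2) and (3).
\end{proof}

\begin{theorem}\label{thm:secant}
Let $x\in X$ be general and let $Z_1,Z_2$ be irreducible components of $Z_x$, possibly equal. Then the join of $Z_1^\vee$ and $Z_2^\vee$ is the whole projectivized cotangent space, unless $Z_1=Z_2$ is a linear subspace.
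\end{theorem}

\begin{proof}
Assume that the join is a proper subvariety. Let $(\xi_1,\xi_2)$ be a general point of the product of the cones over $Z_1^\vee$ and $Z_2^\vee$, and put $y_j=(x,\xi_j)$. By Terracini's lemma,
\begin{equation}\label{eq:meet}
\Lambda_{\xi_1}\cap\Lambda_{\xi_2}\neq0 .
\end{equation}

\smallskip\noindent\emph{Step 1: the two leaves share a curve of $X$.}
By Lemma~\ref{lem:leaves}(2), the general leaves of $\cN$ are algebraic. So they are the fibers of a rational map $h:Y\dashrightarrow B$ to a Chow variety. The pair $(y_1,y_2)$ is a general point of a component $Y'$ of $Y\times_XY$ that dominates both factors. The tangent space of $Y'$ there is $T_{y_1}Y\times_{T_xX}T_{y_2}Y$. By Lemma~\ref{lem:leaves}(1), the differential of $h\times h:Y'\dashrightarrow B\times B$ has kernel isomorphic to $\Lambda_{\xi_1}\cap\Lambda_{\xi_2}$. By \eqref{eq:meet} and generic smoothness, the fiber through $(y_1,y_2)$ has positive dimension. Hence the complete scheme $\Pi_{y_1}\times_X\Pi_{y_2}$ contains a curve through $(y_1,y_2)$.

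Normalizing it, we get a smooth projective curve $\Gamma$, a point $o\in\Gamma$ and morphisms $\gamma_j:\Gamma\to\Pi_{y_j}$ with
\[
\gamma_j(o)=y_j,\qquad \pi\circ\gamma_1=\pi\circ\gamma_2=:\gamma .
\]
The map $\gamma$ is nonconstant, because the fibers of $\pi$ are affine. We regard $\gamma_2$ as a morphism of bundles $\eta:\gamma^*T_X\to\OO_\Gamma$, whose value at $o$ is $\xi_2$.

\smallskip\noindent\emph{Step 2: $\xi_2$ vanishes on $\Lambda_{\xi_1}$.}
Choose a general lift $g$ with $g(0)=y_1$, let $f=\pi\circ g$, and let $y'$ be a general point on $g$. The lift with its two marked points is a general point of $\cP\times_\cS\cP$. So Lemma~\ref{lem:leaves} applies at $y'$, and $\Pi_{y'}=\Pi_{y_1}$. Take the family $u:\cU\to\Pi_{y_1}$ of lifts through $y'$ that contains $g$. The point $(g,0)$ is general in $\cU$, so $u$ is a local isomorphism there. After replacing $\Gamma$ by a finite cover, we may therefore lift $\gamma_1$ to a morphism $\Gamma\to\cU$ that sends $o$ to $(g,0)$.

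Consider the ruled surface $S=\Gamma\times_A\cU$, with its morphism to $X$ and its fiber class $\Phi$. It has a section $s_0$ that is contracted to $\pi(y')$, and a section $s_1$ on which the morphism to $X$ is $\gamma$. Write $s_1\equiv s_0+j\Phi$. The pullback of an ample divisor of $X$ has degree $0$ on $s_0$ and positive degree on $s_1$ and on $\Phi$. Hence $j>0$ and
\[
\deg T_{S/\Gamma}|_{s_1}=s_1^2=s_1\cdot s_0+j>0 .
\]
It follows that the composite
\[
T_{S/\Gamma}|_{s_1}\longrightarrow\gamma^*T_X\xrightarrow{\ \eta\ }\OO_\Gamma
\]
is zero. At $o$ this says $\xi_2(f'(0))=0$. Since $f'(0)$ is a general direction in $\Lambda_{\xi_1}$, the claim follows.

\smallskip\noindent\emph{Step 3: conclusion.}
As $\xi_1$ varies, the spaces $\Lambda_{\xi_1}$ sweep out a dense subset of the cone over $Z_1$. By Step 2, every hyperplane in $Z_2^\vee$ contains $Z_1$. So the embedded tangent space at a general point of $Z_2$ contains $Z_1$. Both have dimension $p$, so they coincide. Thus $Z_1$ is a linear subspace containing the general point of $Z_2$, and $Z_1=Z_2$.
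\end{proof}

\subsection{Characterizing the variety}
If an ample vector bundle maps nontrivially to $\Sym^mT_X$, then $X$ is uniruled. Otherwise $\Omega_X$ would be nef on a general complete intersection curve of high degree \cite{Miy87}, and the map would vanish on every such curve. So under the hypotheses of our theorems we may fix a dominating family $\cK$ of least degree with respect to an ample divisor.

Consider the following condition on a vector bundle $\cF$ and integers $l,m$.
\begin{itemize}[leftmargin=*]
\item \textbf{Condition $(l,m)$}: there is a nonzero morphism $\varphi:\cF\to\Sym^mT_X$, and for every standard member $f$ of $\cK$ all summands of $f^*\cF$ have degree at least $l$.
\end{itemize}
For $\cF=\Sym^k\cE$ with $\cE$ ample we can take $l=k$. For $\cF=\cL^k$ we can take $l=kd$, where $d=\cL\cdot C$. We view elements of $\Sym^mT_xX$ as polynomials on $T_x^*X$.

\begin{lemma}\label{lem:mult}
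Assume Condition $(l,m)$. Let $x$ be general and let $q\neq0$ lie in the image of $\varphi_x$.
\begin{enumerate}[leftmargin=*]
\item We have $l\leq2m$. If $p>0$, then $l\leq m$.
\item The multiplicity $\mu$ of $q$ along any component of $Z_x^\vee$ is at least $l/2$.
\item If that component is not a hypersurface, then $\mu\geq l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be a standard member through $x$. Choose a basis $v,t_1,\dots,t_p,w_1,\dots,w_{n-1-p}$ of $T_xX$ adapted to \eqref{eq:standard}, with $v=f'(0)$. The map $f^*\varphi$ takes values in the summands of $\Sym^mf^*T_X$ of degree at least $l$. Hence
\begin{equation}\label{eq:weights}
q=\sum_{2j+|\beta|\geq l}c_{j\beta}(w)\,v^jt^\beta
\end{equation}
for some polynomials $c_{j\beta}$. This gives $l\leq2m$. If $l>m$, every term has $j>0$, so $v$ divides $q$. This can hold for only finitely many directions $v$, so $p=0$. This proves (1). Since $N_f=\{v=t_1=\dots=t_p=0\}$, assertion (2) also follows from \eqref{eq:weights}.

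For (3), let $\xi$ be a general point of the component, and let $q_\xi\neq0$ be the leading form, of degree $\mu$, of the Taylor expansion of $q$ at $\xi$. Take a general $v\in\Lambda_\xi$ and a member $f$ as in \eqref{eq:contact}. The multiplicity of $q$ is at least $\mu$ along $N_f$, so only terms with $j+|\beta|\geq\mu$ occur in \eqref{eq:weights}. Therefore
\[
q_\xi=\sum_{j+|\beta|=\mu,\ \ 2j+|\beta|\geq l}c_{j\beta}(\xi)\,v^jt^\beta .
\]
If $\mu<l$, then $v$ divides $q_\xi$. But $q_\xi$ does not depend on $v$, and $\dim\Lambda_\xi\geq2$. So $q_\xi$ would have infinitely many pairwise nonproportional linear factors, which is absurd.
\end{proof}

We can now list the possible VMRTs. The divisorial part of the next proof is the argument behind Theorem~\ref{thm:FL}.

\begin{proposition}\label{prop:three}
Assume Condition $(l,m)$ with $2l>m$. Then one of the following holds.
\begin{enumerate}[label=\textup{(\Alph*)},leftmargin=*]
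\item $Z_x$ is linear for general $x$.
\item $Y$ is the zero divisor of a section $\sigma$ of $\Sym^2T_X\otimes\cM^{-1}$, where $\cM$ is a line bundle with $\cM\cdot C=2$, and $l\leq m$.
\item $Y$ is the zero divisor of a section $\sigma$ of $\Sym^3T_X\otimes\cM^{-1}$, where $\cM$ is a line bundle with $\cM\cdot C=2$, and $3l\leq2m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $Z_x$ is not linear. By Theorem~\ref{thm:secant}, the secant lines of $Z_x^\vee$ fill the ambient space. So for $q$ as in Lemma~\ref{lem:mult}, some line through two distinct points of $Z_x^\vee$ is not contained in $\{q=0\}$. If $Y$ were not a divisor, Lemma~\ref{lem:mult}(3) applied on this line would give $m\geq2l$. Hence $Y$ is a divisor.

Since $Y$ is a prime divisor invariant under scaling of the fibers, it is the zero divisor of a section $\sigma$ of $\Sym^aT_X\otimes\cM^{-1}$, for some $a\geq1$ and some line bundle $\cM$. For general $x$, the polynomial $\sigma_x$ is a reduced equation of $Z_x^\vee$. As $Z_x$ is not a single point, $a\geq2$. Put $b=\cM\cdot C$. Lemma~\ref{lem:mult}(2), applied to $\sigma:\cM\to\Sym^aT_X$, gives $b\leq2$.

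Write $\varphi=\sigma^\mu\varphi'$ with $\mu$ maximal, where $\varphi':\cF\otimes\cM^{-\mu}\to\Sym^{m-a\mu}T_X$. Then $\varphi'$ does not vanish identically on $Y$. Evaluating it on a general lift gives a nonzero map $f^*(\cF\otimes\cM^{-\mu})\to\OO_{\PP^1}$. Hence $l\leq\mu b$. In particular $b>0$, and
\[
al\leq a\mu b\leq bm<2bl .
\]
Thus $2\leq a<2b\leq4$. This forces $b=2$ and $a\in\{2,3\}$, and then $al\leq2m$.
\end{proof}

In cases (A) and (B), let $\cW\subseteq T_X$ be the saturated subsheaf whose general fiber is the linear span of $Z_x$, and let $r$ be its rank. In case (A) we have $r=p+1$. In case (B), $\sigma_x$ is a nondegenerate element of $\Sym^2\cW_x$ and $Z_x$ is the dual quadric, so $r=p+2$. Taking a determinant gives the degree of $\cW$.

\begin{lemma}\label{lem:det}
In cases \textup{(A)} and \textup{(B)}, $c_1(T_X/\cW)\cdot C=0$. If $X$ has Picard number $1$, then $\cW=T_X$, and in case \textup{(B)} the tensor $\sigma$ is nondegenerate at every point.
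\end{lemma}

\begin{proof}
A general member $f$ avoids the locus where $T_X/\cW$ is not locally free. The subbundle $f^*\cW$ contains the positive part of \eqref{eq:standard}, because the span of the VMRT contains its tangent spaces. So $f^*(T_X/\cW)$ is a quotient of a trivial bundle, and $c_1(\cW)\cdot C\leq p+2$. In case (A), $f^*\cW$ is the positive part itself, and equality holds. In case (B),
\[
0\neq\det\sigma\in H^0\left(X,(\det\cW)^{\otimes2}\otimes\cM^{-r}\right).
\]
Since $\cM\cdot C=2$, this gives $c_1(\cW)\cdot C\geq r=p+2$, and equality holds again.

If $X$ has Picard number $1$, it is Fano, and a line bundle of degree $0$ on $C$ is trivial. If $r<n$, the determinant of $(T_X/\cW)^\vee\subseteq\Omega_X$ is then a nonzero holomorphic $(n-r)$-form. A Fano manifold has no such form, so $\cW=T_X$. In case (B), $\det\sigma$ is a nonzero section of a trivial line bundle, so it vanishes nowhere.
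\end{proof}

\begin{theorem}\label{thm:bundle}
Suppose that $X$ has Picard number $1$ and that there is a nonzero morphism $\Sym^k\cE\to\Sym^mT_X$ with $\cE$ ample and $3k>2m>0$. Then $X\cong\PP^n$ or $X\cong Q_n$.
\end{theorem}

\begin{proof}
The variety $X$ is Fano, so we may assume $n\geq3$. Apply Proposition~\ref{prop:three} with $l=k$. Case (C) is excluded, and Lemma~\ref{lem:det} gives $r=n$.

In case (A), $-K_X\cdot C=n+1$. By the choice of $\cK$, every rational curve through a general point has anticanonical degree at least $n+1$. A uniruled manifold with this property is $\PP^n$ \cite[Corollary 0.4]{CMSB02}.

In case (B), $\sigma$ is a holomorphic conformal structure on $X$. A uniruled projective manifold of dimension at least $3$ with such a structure is a hyperquadric \cite{HM97}.
\end{proof}

For line bundles we use instead the theorem of Kobayashi and Ochiai \cite{KO73}: a polarized manifold $(F,\cL)$ of dimension $r$ is $(\PP^r,\OO(1))$ if $-K_F=(r+1)\cL$, and is $(Q_r,\OO(1))$ if $-K_F=r\cL$.

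\begin{lemma}\label{lem:fibers}
Let $X$ have any Picard number, let $\cL$ be ample, and put $d=\cL\cdot C$.
\begin{enumerate}[leftmargin=*]
\item If $d=1$, then $(X,\cL)$ is fibered in $(\PP^r,\OO(1))$ in case \textup{(A)}, and in $(Q_r,\OO(1))$ in case \textup{(B)}.
\item In case \textup{(A)} with $p=0$, it is fibered in $(\PP^1,\OO(d))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Curves of degree $1$ cannot break, so $\cK$ is proper. By \cite[IV.4.16]{Kol96}, a dense open subset of $X$ has a proper morphism whose fibers are the classes of points joined by chains of members of $\cK$. Let $F$ be a general fiber. It is smooth with trivial normal bundle, and every curve in $F$ is numerically proportional to $C$ in $X$ \cite[IV.3.13.3]{Kol96}. Hence $-K_F\equiv(p+2)\cL|_F$. So $F$ is Fano, and numerical and linear equivalence agree on $F$.

The members through a point of $F$ lie in $F$, so $\cW|_F\subseteq T_F$. The determinant of the quotient is $\det(T_X/\cW)|_F$, which is trivial by Lemma~\ref{lem:det}. As $F$ has no nonzero holomorphic forms of positive degree, $\dim F=r$. The Kobayashi--Ochiai theorem now applies, since $p+2=r+1$ in case (A) and $p+2=r$ in case (B).

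(2) Here $\cW$ is a foliation of rank $1$. A general member of $\cK$ is a leaf along which $\cW$ is regular, and its normal bundle is trivial. These curves are therefore the fibers of a proper morphism on a dense open subset of $X$.
\end{proof}

\begin{theorem}\label{thm:line}
Let $\cL$ be ample with $\alpha=\alpha(X,\cL)>1/2$. Then one of the following holds.
\begin{enumerate}[leftmargin=*]
\item $(X,\cL)$ is fibered in $(\PP^1,\OO(d))$ with $d\leq3$, and $\alpha\leq2/d$.
\item $(X,\cL)$ is fibered in $(\PP^r,\OO(1))$ or $(Q_r,\OO(1))$ with $r\geq2$, and $\alpha\leq1$.
\item Case \textup{(C)} holds with $\cL\cdot C=1$, and $\alpha\leq2/3$.
\end{enumerate}
If $X$ has Picard number $1$, then the fiber in \textup{(1)} and \textup{(2)} is $X$ itself, $\cM\cong\cL^2$ in \textup{(3)}, and all three bounds on $\alpha$ are equalities.
\end{theorem}

\begin{proof}
Take any nonzero section of $\Sym^mT_X\otimes\cL^{-k}$ with $2k>m$, and apply Proposition~\ref{prop:three} with $l=kd$. Which of (A), (B), (C) occurs depends only on $\cK$. So a bound on $k/m$ in each case is a bound on $\alpha$.

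In case (A) with $p=0$, Lemma~\ref{lem:mult}(1) gives $kd\leq2m<4k$, and Lemma~\ref{lem:fibers}(2) gives (1). In case (A) with $p>0$, and in case (B), we have $kd\leq m<2k$. So $d=1$, and Lemma~\ref{lem:fibers}(1) gives (2). In case (C) we have $3kd\leq2m<4k$, which gives (3).

Let the Picard number be $1$. In (1) and (2) we have $r=n$ by Lemma~\ref{lem:det}. The bounds are attained, because $T_{\PP^1}=\OO(2)$, $\OO(1)\subseteq T_{\PP^n}$ and $\OO(2)\subseteq\Sym^2T_{Q_n}$. In (3), $\Pic X=\mathbb Z\cL$, so $\cM\cong\cL^2$ and $\sigma$ attains the bound.
\end{proof}

The next result treats differential operators. Here the stronger multiplicity bound holds even when $Z_x^\vee$ is a hypersurface.

\begin{theorem}\label{thm:operators}
If $R=\bigoplus_jH^0(X,\cL^j)$ has a nonzero homogeneous differential operator of order $m$ and degree $-k$ with $2k>m$, then $(X,\cL)$ is fibered in $(\PP^r,\OO(1))$ for some $r\geq1$. If $X$ has Picard number $1$, then $r=n$.
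\end{theorem}

\begin{proof}
Let $0\to\OO_X\to\widehat T\to T_X\to0$ be the Atiyah extension of $\cL$. The punctured cone is a $\mathbb C^*$-bundle over $X$, and its tangent bundle is the pullback of $\widehat T$. So the principal symbol of the operator is a nonzero section $\widehat q$ of $\Sym^m\widehat T\otimes\cL^{-k}$. We may replace $m$ by the least integer for which such a section exists. The exact sequence
\[
0\to\Sym^{m-1}\widehat T\to\Sym^m\widehat T\to\Sym^mT_X\to0
\]
then shows that the image $q\in H^0(X,\Sym^mT_X\otimes\cL^{-k})$ of $\widehat q$ is nonzero. In particular $X$ is uniruled.

Let $f$ be a standard member of $\cK$ and put $d=\cL\cdot C$. On the summand $\OO(2)=T_{\PP^1}$ of \eqref{eq:standard}, the Atiyah extension has class $c_1(f^*\cL)\neq0$. Hence
\[
f^*\widehat T\cong\OO(1)^{\oplus(p+2)}\oplus\OO^{\oplus(n-1-p)} .
\]
Each monomial of $\widehat q$ at $x=f(0)$ therefore has at least $kd$ factors from the positive part, and this part maps into $T_f^+$. So $kd\leq m$, which forces $d=1$, and $q_x$ has multiplicity at least $k$ along $N_f$.

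If $Z_x$ were not linear, Theorem~\ref{thm:secant} would provide a secant line of $Z_x^\vee$ on which $q_x$ does not vanish identically. This would give $m\geq2k$. So case (A) holds, and Lemmas~\ref{lem:fibers}(1) and~\ref{lem:det} finish the proof.
\end{proof}

\subsection{Characterizing $X$ when $\alpha(X,\cL)=2/3$}
We begin with examples showing that the constants and the hypotheses cannot be improved.

\begin{remark}\label{rem:sharp}
Let $U$ and $Q$ denote the tautological subbundle and quotient bundle on a Grassmannian.
\begin{enumerate}[leftmargin=*]
\item On $\LG(3,6)$ we have $T_X=\Sym^2U^\vee$. The determinant of a symmetric $3\times3$ matrix gives $\OO(2)=(\det U^\vee)^{\otimes2}\subseteq\Sym^3T_X$, so $\alpha=2/3$. The cubic norms of the other simple Jordan algebras of rank $3$ do the same for $\Gr(3,6)$, the $15$-dimensional spinor variety and $E_7/P_7$.
\item On $\Gr(2,N)$ with $N\geq5$, the bundle $\Sym^2T_X(-1)$ contains $\bigwedge^2Q$, which has sections. The VMRT $\PP^1\times\PP^{N-3}$ is dual defective, so $\alpha=1/2$.
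\item On the cone $x_1^2+\dots+x_{n+2}^2=0$ over $Q_n$, the classical operator
\[
x_1\sum_j\partial_j^2-\Bigl(2\sum_jx_j\partial_j+n\Bigr)\partial_1
\]
has order $2$ and degree $-1$. So the inequality in Theorem~\ref{thm:operators} must be strict.
\item Let $\mathcal A$ be an ample line bundle on any projective manifold $B$. Let $X=\PP(\mathcal A\oplus\mathcal A^N)$, with tautological bundle $\cL$. Then $NT_{X/B}-(N-1)\cL=(N+1)(\cL-N\mathcal A)$ is effective, so $\alpha\geq1-1/N$. Fibrations are therefore unavoidable in Theorem~\ref{thm:general}(1).
\end{enumerate}
\end{remark}

We do not classify the varieties in Theorem~\ref{thm:main}(3) in general. Under an additional assumption on the VMRT, known results identify them.

\begin{proposition}
In Theorem~\ref{thm:main}\textup{(3)}, suppose that $Z_x$ is irreducible, smooth and linearly normal for general $x$. Then $X$ is one of the four varieties in Remark~\ref{rem:sharp}\textup{(1)}, or a del Pezzo fivefold whose VMRT is the cubic surface scroll.
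\end{proposition}

\begin{proof}
By Zak's classification of varieties of codegree $3$ \cite[IV.5]{Zak93}, a smooth linearly normal variety whose dual is a cubic hypersurface is the cubic surface scroll or one of the four Severi varieties. Let $W\subseteq T_xX$ be the span of $Z_x$. The tangent lines of $Z_x$ span $\bigwedge^2W$. For the Veronese surface this holds because $\bigwedge^2\Sym^2\mathbb C^3$ is an irreducible representation. In the other cases it holds because $Z_x$ is smooth with $2(\dim Z_x+1)>\dim W$ \cite[\S2]{Hwa01}. When the tangent lines span $\bigwedge^2W$, the distribution spanned by the VMRT is integrable, and in Picard number $1$ it is then all of $T_X$ \cite[\S2]{Hwa01}.

If $Z_x$ is the cubic scroll, then $n=5$ and $-K_X=4\cL$. If $Z_x$ is a Severi variety, it is the VMRT of one of the four Hermitian symmetric spaces in Remark~\ref{rem:sharp}(1). A Fano manifold of Picard number $1$ with the VMRT of an irreducible Hermitian symmetric space is isomorphic to that space \cite{Mok08}.
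\end{proof}

Theorems~\ref{thm:bundle} and~\ref{thm:line} together give Theorem~\ref{thm:main}. Since $(\PP^1,\OO(2))\cong(Q_1,\OO(1))$, Theorems~\ref{thm:line} and~\ref{thm:operators} give Theorem~\ref{thm:general}.

\end{document}
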